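\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,a4wide}

\theoremstyle{plain}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{open}[theorem]{Open Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[Controlled extensions and Lipschitz reparametrizations]{Controlled extensions and Lipschitz reparametrizations for arbitrary targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

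\begin{document}

\begin{abstract}
We study when maps $\phi\in W^{1,p}(\Sp^m,N)$, $1<p<m$, extend to maps $B^{m+1}\to N$ with a control in the optimal space $W^{1,q}$, $q=\frac{m+1}{m}p$. If $[p,q]$ contains no integer, we obtain a linear control for every target, with a constant independent of the target. For the other noninteger $p$ we characterize the closed manifolds $N$ for which a control exists. For spheres we treat all exponents, which solves a problem of Petrache and Rivi\`ere. The main tool is the following fact: a Sobolev map into any metric space, with exponent above the dimension, becomes Lipschitz after a change of variables, with a linear bound. We also deduce that a quadratic isoperimetric inequality implies Lipschitz $1$-connectedness.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\noindent
A function in $W^{1,p}(\Sp^m)$, $p>1$, has an extension to the ball whose gradient is controlled in $L^q$ for $q=\frac{m+1}{m}p$, and by scaling no larger exponent is possible. This gain of integrability underlies many comparison arguments in the calculus of variations. The linear constructions proceed by averaging, which destroys any constraint on the values. The classical remedy is the projection method of R. Hardt, D. Kinderlehrer and F.-H. Lin \cite{HKL,HL}, and it needs a highly connected target.

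In this paper we replace averages in the target by changes of variables in the domain, which respect every constraint.

\subsection{Controlled extensions}
Let $N\subset\R^\nu$ be a closed set. By a closed manifold we mean a compact connected smooth submanifold of $\R^\nu$ without boundary. Fix $1<p<m$ and $q=\frac{m+1}{m}p$. We say that $N$ has \emph{controlled extensions} if there is a nondecreasing $f:\R^+\to\R^+$ such that every $\phi\in W^{1,p}(\Sp^m,N)$ is the trace of some $u\in W^{1,q}(B^{m+1},N)$ with
\[
\|\nabla u\|_{L^q(B^{m+1})}\le f\big(\|\nabla\phi\|_{L^p(\Sp^m)}\big).
\]
The control is \emph{linear} if we may take $f(t)=Ct$.

In their work on global gauges, M. Petrache and T. Rivi\`ere asked for which $m,n,p$ the sphere $\Sp^n$ has controlled extensions \cite[Open Problem 1.4]{PR}. The projection method applies when $q<n+1$, so the question concerns $q\ge n+1$. For the limit exponent $p=m$ they replaced $L^{m+1}$ by the Lorentz space $L^{m+1,\infty}$, and they obtained an exponential control for maps $\Sp^3\to\Sp^3$. Petrache and J. Van Schaftingen \cite{PVS} extended this to all dimensions and all closed manifolds. Their bound is doubly exponential in the trace energy, and it was improved to an exponential one in \cite{BVS}.

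For $p<m$, later work has concentrated on data in the larger trace space $W^{1-1/q,q}$. Obstructions were found in \cite{HL,BD,Be,MVS}. Van Schaftingen \cite{VS} then proved that for $k=\lfloor q\rfloor\ge2$ all such data extend if and only if $\pi_1(N),\dots,\pi_{k-2}(N)$ are finite and $\pi_{k-1}(N)=0$. The sphere $\Sp^n$ violates this condition whenever $q\ge n+1$. We will see that the answer for $W^{1,p}$ data is quite different. It involves the following notion.

\begin{definition}
A metric space $X$ has \emph{Lipschitz $k$-fillings}, with constant $A$, if every $L$-Lipschitz map $\Sp^{k-1}\to X$ has an $AL$-Lipschitz extension $\bar B^k\to X$. A closed manifold satisfies $(L_k)$ if the same holds for all null-homotopic maps.
\end{definition}

In a closed manifold, maps with small $L$ are filled by projecting a cone, so a bound $A(L+1)$ is enough for $(L_k)$. A. Berdnikov and F. Manin \cite[Theorem A]{BM} proved that null-homotopic $L$-Lipschitz maps from a fixed finite complex into a simply connected compact symmetric space have $C(L+1)$-Lipschitz null-homotopies. Thus these spaces satisfy $(L_k)$ for every $k$, and so does $\Sp^1$, by lifting. Our first main result is the following.

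\begin{theoremA}
Let $1<p<m$, $q=\frac{m+1}{m}p$ and $k=\lfloor q\rfloor$.
\begin{enumerate}
\item If $k<p$, every closed set $N\subset\R^\nu$ has linearly controlled extensions, with a constant depending only on $m$ and $p$.
\item If $k>p$, a closed manifold $N$ has controlled extensions if and only if $\pi_{k-1}(N)=0$ and $(L_k)$ holds. In that case the control is linear.
\item If $k=p$, every closed manifold satisfying $(L_k)$ has linearly controlled extensions.
\end{enumerate}
\end{theoremA}

For spheres this answers the question completely. The same construction gives a linear bound at the limit exponent.

\begin{theoremB}
Let $m\ge2$ and $n\ge1$.
\begin{enumerate}
\item Let $p,q,k$ be as in Theorem A. If $k\le p$ or $\pi_{k-1}(\Sp^n)=0$, then $\Sp^n$ has linearly controlled extensions. Otherwise some $\phi\in W^{1,p}(\Sp^m,\Sp^n)$ has no extension in $W^{1,q}(B^{m+1},\Sp^n)$.
\item Every $\phi\in W^{1,m}(\Sp^m,\Sp^n)$ has an $\Sp^n$-valued extension $u$ with
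\[
\|\nabla u\|_{L^{m+1,\infty}(B^{m+1})}\le C\|\nabla\phi\|_{L^m(\Sp^m)}.
\]
The same holds for every closed manifold satisfying $(L_m)$.
\end{enumerate}
\end{theoremB}

\begin{rmk}
Theorem B corrects two statements in the arXiv version of \cite{PR}. Theorem D and Proposition 1.7 there assert that $\Sp^2$-valued data extend also when $p<3\le q$. The Hopf lift used in their proof needs $\phi^*\omega_{\Sp^2}$ to be closed, which can fail for $p<3$. Also, the obstruction of \cite{BD} quoted there for $\Sp^1$ and $q\ge3$ concerns the trace space and does not affect $W^{1,p}$ data.
\end{rmk}

A gain of integrability for extensions gives one for quasiminimizers. We call $u\in W^{1,q}_{loc}(\Omega,N)$ a \emph{$K$-quasiminimizer} if $\int_B|\nabla u|^q\le K\int_B|\nabla v|^q$ for all balls $B\Subset\Omega$ and all $v\in W^{1,q}(B,N)$ with the same trace as $u$. For $(\lfloor q\rfloor-1)$-connected targets the next result follows from the method of \cite{HKL}.

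\begin{corollary}[higher integrability]\label{cor:gehring}
Let $\Omega\subset\R^{m+1}$ be open and $1<q<m+1$. If $q$ is not an integer, every $K$-quasiminimizer with values in a closed set $N$ belongs to $W^{1,q+\epsilon}_{loc}$, with $\epsilon=\epsilon(m,q,K)>0$. If $q$ is an integer, the same holds for closed manifolds satisfying $(L_q)$, with $\epsilon$ depending also on $N$.
\end{corollary}

In case (3) of Theorem A we only give a sufficient condition, so the following remains open.

\begin{open}
For an integer $1<p<m$, characterize the closed manifolds which have controlled extensions.
\end{open}

\subsection{Lipschitz reparametrization of Sobolev maps}
Let $v$ be a continuous map from a Euclidean domain to a metric space $X$. We call $g\ge0$ a \emph{gradient bound} for $v$ if for every $1$-Lipschitz $\varphi:X\to\R$ we have $\varphi\circ v\in W^{1,1}_{loc}$ and $|\nabla(\varphi\circ v)|\le g$ a.e. The existence of a gradient bound in $L^p$ is Reshetnyak's definition of $W^{1,p}$ \cite{Re}. For $X\subset\R^\nu$ one can take $g=|\nabla v|$.

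A curve of finite length becomes Lipschitz when it is parametrized by arclength. The construction behind Theorem A gives a counterpart of this fact in every dimension.

\begin{theoremC}
Let $p>\ell\ge1$. There is $C=C(\ell,p)$ such that the following holds for every metric space $X$.
\begin{enumerate}
\item Let $v:\bar B^\ell\to X$ be continuous, with gradient bound $g\in L^p$ and with Lipschitz boundary values. Then there is a $C$-Lipschitz map $\Phi:\bar B^\ell\to\bar B^\ell$, equal to the identity on $\partial B^\ell$, such that
\[
\Lip(v\circ\Phi)\le C\big(\|g\|_{L^p}+\Lip(v|_{\partial B^\ell})\big).
\]
\item Let $v:\R^\ell\to X$ be continuous, with gradient bound $g\in L^p_{loc}$. Let $\lambda>0$ be such that
$G=\{x:\sup_{r>0}\fint_{B_r(x)}g^p\le\lambda^p\}$
is not empty. Then there is a $C$-Lipschitz map $\Phi:\R^\ell\to\R^\ell$, equal to the identity on $G$, such that $v\circ\Phi$ is $C\lambda$-Lipschitz.
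\end{enumerate}
\end{theoremC}

Part (2) is the Lipschitz truncation of E. Acerbi and N. Fusco \cite{AF}, with the additional property that the truncated map takes its values in the image of $v$. The usual proof requires a Lipschitz extension theorem for the target, as in \cite{LS}. Part (1) fails for $p=\ell\ge2$, because $\Phi$ is onto and a function in $C_c^\infty(B^\ell)$ with small $\ell$-energy can have large oscillation.

A metric space satisfies a \emph{quadratic isoperimetric inequality} if every closed Lipschitz curve of length $r$ bounds a Lipschitz disc of area at most $Cr^2$. This clearly holds if the space has Lipschitz $2$-fillings. In the opposite direction, A. Lytchak, S. Wenger and R. Young \cite{LWY} obtained $\alpha$-H\"older fillings for every $\alpha<1$. We reach $\alpha=1$.

\begin{theoremD}
A complete, locally compact, geodesic metric space which satisfies a quadratic isoperimetric inequality has Lipschitz $2$-fillings, that is, it is Lipschitz $1$-connected. In particular a closed manifold satisfies $(L_2)$ if and only if the Dehn function of its fundamental group is at most quadratic.
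\end{theoremD}

\subsection{Ingredients used in the construction}
We factor a Sobolev map through its own domain, endowed with the conformal metric given by a maximal function of the gradient. Metrics of this kind go back to G. David and S. Semmes \cite{DS}. The map is Lipschitz for the new metric. We prove that the resulting space has Lipschitz $j$-fillings for all $j$ below the Sobolev exponent. Extensions are then built on the skeleta of a Whitney triangulation and completed by homogeneous extension, as in \cite{VS}.

An averaging argument easily gives fillings in $W^{1,s}$ with $s>j$, and the main task is to make them Lipschitz. We keep such a filling where its gradient is moderate, cut the rest into small cells, and fill these again. The idea of refilling the cells of a bad set is used in \cite{LWY}. By itself it loses a constant factor at each generation. We avoid the loss by first \emph{inflating} the cells until their boundary maps are as slow as the original one. There is enough room for this because $s>j$.

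In the plane, sets of small measure can be stretched by means of a covering by strips \cite{ACP,FK}. Our inflation map works in every dimension because we do not ask it to be injective. It combines Brenier's theorem \cite{Br}, Minty's parametrization of monotone maps \cite{Mi}, and the standard use of the Lov\'asz local lemma to find independent transversals \cite[Ch. 5]{AS}.

\subsection{Plan of the paper}
Section \ref{sec:infl} contains the inflation map, which is used in Section \ref{sec:improve} to pass from Sobolev to Lipschitz fillings. In Section \ref{sec:fact} we prove the factorization and Theorems C and D. The extensions are constructed in Section \ref{sec:ext}. Section \ref{sec:nec} treats the obstructions and concludes the proofs of Theorems A and B. Appendix \ref{sec:whitney} recalls the facts about Whitney triangulations that we use.

\section{Inflating a family of small balls}\label{sec:infl}
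\noindent
In this section all balls lie in $\R^k$, and $c_k=3200^{-k}$. No upper bound on the ratios $R_i/r_i$ is assumed below.

\begin{proposition}[inflation]\label{prop:infl}
Let $B_{r_i}(x_i)\subset B_{1/2}$ be at most countably many disjoint balls. Let $R_i\ge r_i$ satisfy
\begin{equation}\label{eq:radii}
\sum_iR_i^k\le c_k,\qquad |R_i-R_j|\le\tfrac18|x_i-x_j|.
\end{equation}
Then there are balls $D_i=B_{R_i}(y_i)\subset B_{3/4}$ with disjoint closures and a $6$-Lipschitz map $\Theta:\bar B_1\to\bar B_1$, equal to the identity on $\partial B_1$, such that for every $i$
\[
\Theta(z)=x_i+\frac{r_i}{R_i}(z-y_i)\ \text{ for }z\in\bar D_i,\qquad \Theta(z)\notin B_{r_i/2}(x_i)\ \text{ for }z\notin D_i.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{A monotone contraction with large fibers.} Put $a=100(\sum_iR_i^k)^{1/k}\le\frac1{32}$. The Lebesgue measure on $B_a$ has the same mass as $\sum_i|B_{100R_i}|\delta_{x_i}$. By Brenier's theorem \cite{Br}, the gradient of some convex function $\varphi:\R^k\to\R$ pushes the first measure to the second. Thus $P_i=\{\zeta\in B_a:\nabla\varphi(\zeta)=x_i\}$ has measure $|B_{100R_i}|$. The function
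\[
\psi(x)=\max_{|\zeta|\le a}\big(x\cdot\zeta-\varphi(\zeta)\big)
\]
is convex and $a$-Lipschitz. For $x=x_i$ the maximum is attained at every point of $P_i$, so $P_i\subset\partial\psi(x_i)$.

Let $J(y)$ be the minimizer of $x\mapsto\psi(x)+\frac12|x-y|^2$. It is characterized by $y-J(y)\in\partial\psi(J(y))$. Since $\partial\psi$ is monotone and bounded by $a$,
\begin{equation}\label{eq:mono}
|J(y)-J(y')|^2\le\big(J(y)-J(y')\big)\cdot(y-y'),\qquad|J(y)-y|\le a.
\end{equation}
In particular $J$ is $1$-Lipschitz. It equals $x_i$ on the closure of $C_i:=x_i+P_i$, so the sets $C_i$ are disjoint.

\textbf{Step 2.} \emph{Choice of the centers.} We claim that there are $y_i\in\bar C_i$ with
\begin{equation}\label{eq:sep}
|y_i-y_j|\ge2R_i+2R_j\quad\text{for }i\ne j.
\end{equation}
The sets $\bar C_i$ are compact, so it suffices to treat finitely many indices. Choose the $y_i\in C_i$ independently and uniformly, and let $E_{ij}$ be the event that \eqref{eq:sep} fails for the pair $i,j$.

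If $E_{ij}$ occurs, then $|x_i-x_j|\le|y_i-y_j|<2R_i+2R_j$. By \eqref{eq:radii} this gives $\frac35R_i\le R_j\le\frac53R_i$. Hence $y_j\in B_{6R_i}(y_i)$ and $|C_j|\ge|B_{60R_i}|$. Conditioning on $y_i$ and using that the $C_j$ are disjoint, we find
\[
\sum_{j\ne i}\mathbb P(E_{ij})\le\sup_y\sum_j\frac{|C_j\cap B_{6R_i}(y)|}{|B_{60R_i}|}\le\frac1{10}.
\]
The event $E_{ij}$ is independent of the family of events involving neither $i$ nor $j$. Call the other events its neighbors. Their total probability is at most $\frac15$.

The local lemma \cite[Lemma 5.1.1]{AS} states that with positive probability no event occurs, provided there are $t_E\in[0,1)$ with $\mathbb P(E)\le t_E\prod(1-t_{E'})$, the product being over the neighbors $E'$ of $E$. The choice $t_E=2\mathbb P(E)$ works, because the product is then at least $\frac35$. This proves the claim.

\textbf{Step 3.} \emph{Opening the holes.} Define $T:\R^k\to\R^k$ by
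\[
T(z)=y_i+2(|z-y_i|-R_i)_+\frac{z-y_i}{|z-y_i|}\quad\text{on }B_{2R_i}(y_i),
\]
and $T(z)=z$ outside these disjoint balls. This map is $2$-Lipschitz, as a pointwise limit of the maps obtained from finitely many balls. It preserves each $B_{2R_i}(y_i)$ and its complement. Therefore
\[
\nu_i(z)=\frac{z-y_i}{\max\{R_i,|z-y_i|\}}\ \text{ on }B_{2R_i}(y_i),\qquad\nu_i(z)=\frac{T(z)-y_i}{|T(z)-y_i|}\ \text{ elsewhere}
\]
defines an $R_i^{-1}$-Lipschitz map with $|\nu_i|\le1$.

Put $H=J\circ T$, so that $H=x_i$ on $\bar D_i$. For $z\notin\bar D_i$ the vector $T(z)-y_i$ is a positive multiple of $\nu_i(z)$. Since $J(y_i)=x_i$, we deduce from \eqref{eq:mono} that
\begin{equation}\label{eq:acute}
|\nu_i(z)|=1\quad\text{and}\quad(H(z)-x_i)\cdot\nu_i(z)\ge0\qquad\text{for }z\notin D_i.
\end{equation}
Now set
\[
\Theta_0(z)=H(z)+\sum_i\big(r_i-|H(z)-x_i|\big)_+\,\nu_i(z).
\]
The terms of the sum are $3$-Lipschitz and vanish outside the disjoint sets $H^{-1}(B_{r_i}(x_i))$. Hence $\Theta_0$ is $5$-Lipschitz. On $\bar D_i$ it is the required similarity.

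Let $z\notin D_i$. If $t=|H(z)-x_i|<r_i$, then \eqref{eq:acute} gives
\[
|\Theta_0(z)-x_i|^2\ge t^2+(r_i-t)^2\ge r_i^2/2.
\]
If $H(z)\in B_{r_j}(x_j)$ with $j\neq i$, then $\Theta_0(z)\in\bar B_{r_j}(x_j)$. If $H(z)$ lies in none of the balls, then $\Theta_0(z)=H(z)$. In all cases $\Theta_0(z)\notin B_{r_i/2}(x_i)$.

\textbf{Step 4.} \emph{The boundary condition.} We have $|\Theta_0(z)-z|\le a+2\sup_iR_i\le\frac1{16}$ and $\bar D_i\subset B_{3/4}$. Take an $8$-Lipschitz cutoff $\chi$ equal to $1$ on $B_{3/4}$ and to $0$ outside $B_{7/8}$, and let $\Theta=\chi\Theta_0+(1-\chi)\mathrm{id}$. This map is $6$-Lipschitz and sends $\bar B_1$ into itself. For $|z|\ge\frac34$ we have $|\Theta(z)|>\frac12$, so the properties obtained in Step 3 are preserved.
\end{proof}

\section{From Sobolev fillings to Lipschitz fillings}\label{sec:improve}

\begin{proposition}[self-improvement]\label{prop:improve}
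Let $s>k\ge2$, and let $X$ be a complete metric space with Lipschitz $j$-fillings for $1\le j<k$, with constant $A$. Suppose that every $L$-Lipschitz map $\Sp^{k-1}\to X$ has a continuous extension to $\bar B^k$ with a gradient bound of $L^s$-norm at most $AL$. Then $X$ has Lipschitz $k$-fillings, with a constant depending only on $k,s,A$.
\end{proposition}

We embed $X$ isometrically, as a closed subset, in a Banach space $Z$. The proposition follows by iterating the next lemma.

\begin{lemma}[filling up to slow holes]\label{lem:step}
Under the above hypotheses there is $\Lambda=\Lambda(k,s,A)$ with the following property. Let $D\subset\R^k$ be a ball and let $\gamma:\partial D\to X$ be $1$-Lipschitz. Then there are a $\Lambda$-Lipschitz extension $F:\bar D\to Z$ and balls $D_i\subset D$ with disjoint closures such that
\begin{itemize}
\item $\sum_i|D_i|\le c_k|D|$,
\item $F$ takes values in $X$ outside $\bigcup_iD_i$,
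\item $F$ is $1$-Lipschitz on each $\bar D_i$.
\end{itemize}
\end{lemma}

\begin{proof}
The hypotheses do not change if the metric of $X$ is rescaled, so we may assume $D=B_1$. We use two parameters $K$ and $\eta$, to be fixed in Step 4. The constants $C,C_1$ depend only on $k,s,A$.

\textbf{Step 1.} \emph{The bad set.} Rescale the Sobolev extension of $\gamma$ to $B_{1/4}$ and extend it by $\gamma(x/|x|)$. We obtain a continuous $v:\R^k\to X$ with a gradient bound $g\ge1$ such that $\|g\|_{L^s(B_{1/4})}\le C$ and $g=4$ outside $B_{1/4}$. Let
\[
\omega(x,r)=r\Big(\fint_{B_r(x)}g^s\Big)^{1/s},\qquad g^*(x)=\sup_{r>0}\frac{\omega(x,r)}r .
\]
Up to a constant factor, $\omega(x,r)$ equals $r^{1-k/s}\|g\|_{L^s(B_r(x))}$. It is thus continuous, it increases under inclusion of balls, and it tends to $0$ with $r$. Moreover $\omega(x,r)\ge r$, and Morrey's inequality gives
\begin{equation}\label{eq:morrey}
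\diam v(\bar B_r(x))\le C\omega(x,r).
\end{equation}
Consider the open set $\Omega=\{g^*>K\}$ and its complement $G$. By the maximal inequality, $|\{g^*>t\}|\le Ct^{-s}$ for $t\ge8$. Also $g^*\le C$ outside $B_{1/2}$. So for $K$ large
\begin{equation}\label{eq:bad}
\Omega\subset B_{1/2},\qquad\int_\Omega(g^*)^k\le CK^{k-s}.
\end{equation}
By \eqref{eq:morrey}, $v$ is $CK$-Lipschitz on $G$. We may therefore assume $\Omega\ne\emptyset$.

\textbf{Step 2.} \emph{A mesh adapted to $v$.} Let $\delta=\dist(\cdot,G)$ and $0<\eta\le\frac12$. For $x\in\Omega$ let $\rho(x)>0$ be the unique solution of
\[
\omega(x,\rho)=\eta\,(\delta(x)-\rho).
\]
The function $\rho$ is $1$-Lipschitz. Indeed, if $r=\rho(x)-|x-x'|>0$, then
\[
\omega(x',r)\le\omega(x,\rho(x))\le\eta(\delta(x')-r),
\]
and so $\rho(x')\ge r$. Since $\omega(x,r)\ge r$, we also have
\begin{equation}\label{eq:rho}
\rho(x)\le\omega(x,\rho(x))\le\eta\delta(x)\le2\omega(x,\rho(x))\le2\rho(x)g^*(x).
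\end{equation}
If $\bar x\in G$ is a nearest point to $x$, then $B_{\rho}(x)\subset B_{2\delta}(\bar x)$. This gives $\omega(x,\rho)\le(\rho/2\delta)^{1-k/s}\,2\delta K$. Together with \eqref{eq:rho} it yields
\begin{equation}\label{eq:ratio}
\delta/\rho\le(4K/\eta)^{s/(s-k)}\quad\text{on }\Omega .
\end{equation}

\textbf{Step 3.} \emph{Replacement on the bad set.} Triangulate $\Omega$ at scale $\rho$ by Lemma \ref{lem:triang}. By \eqref{eq:morrey} and \eqref{eq:rho}, for every edge $[a,b]$ we have
\[
\|v(a)-v(b)\|\le C\eta\delta(a)\le C\frac{\eta\delta(a)}{\rho(a)}|a-b|.
\]
Lemma \ref{lem:skel} gives a map $V$ from the $(k-1)$-skeleton to $X$, equal to $v$ at the vertices, which is $C\eta\delta/\rho$-Lipschitz on each simplex.

Let $\sigma$ be a $k$-simplex with barycenter $x_\sigma$ and let $a$ be one of its vertices. Put $r_\sigma=\dist(x_\sigma,\partial\sigma)$ and $t_\sigma=r_\sigma/(2\diam\sigma)\ge1/C$. Extend $V$ to $\sigma$, with values in $Z$, by
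\[
V(x_\sigma+t(z-x_\sigma))=V(a)+\min\{1,t/t_\sigma\}\,(V(z)-V(a)),\qquad z\in\partial\sigma,\ t\in[0,1].
\]
Then $V$ maps $\sigma\setminus B_{r_\sigma/2}(x_\sigma)$ into $X$, and for some $C_1\ge1$
\begin{equation}\label{eq:C1}
r_\sigma\Lip(V|_\sigma)\le C_1\eta\,\delta(x_\sigma)=:R_\sigma .
\end{equation}
Set $V=v$ on $G$. Since $\|V-v\|\le C\delta$, the map $V$ is continuous. By \eqref{eq:ratio} and Lemma \ref{lem:glue} it is Lipschitz on $\R^k$, with a constant depending only on $k,s,A,K,\eta$.

\textbf{Step 4.} \emph{Inflation.} Fix $\eta=1/(8C_1)$. Then $R_\sigma=\delta(x_\sigma)/8$, so the second condition in \eqref{eq:radii} holds. By \eqref{eq:rho} we have $r_\sigma\le R_\sigma$, and $R_\sigma^k\le C|\sigma|\,g^*(x)^k$ for every $x\in\sigma$. So \eqref{eq:bad} gives
\[
\sum_\sigma R_\sigma^k\le CK^{k-s}.
\]
Fix $K$ so large that this is at most $c_k$. Apply Proposition \ref{prop:infl} to the balls $B_{r_\sigma}(x_\sigma)$ and put $F=V\circ\Theta$. This map extends $\gamma$ and takes values in $X$ outside the balls $D_\sigma$. On $\bar D_\sigma$ its Lipschitz constant is at most $\frac{r_\sigma}{R_\sigma}\Lip(V|_\sigma)\le1$, by \eqref{eq:C1}.
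\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:improve}]
After rescaling the metric we may assume that $\gamma:\Sp^{k-1}\to X$ is $1$-Lipschitz. Let $F_1$ be given by Lemma \ref{lem:step}. On the boundary of each hole, $F_1$ is $1$-Lipschitz and $X$-valued. We apply the lemma in every hole to get $F_2$, and we continue in this way.

Replacing a $\Lambda$-Lipschitz map on disjoint balls by $\Lambda$-Lipschitz maps with the same boundary values preserves the Lipschitz bound. So all the $F_i$ are $\Lambda$-Lipschitz. The holes of $F_i$ have total measure at most $c_k^i|B_1|$, and outside them the later maps agree with $F_i$. Therefore the $F_i$ converge uniformly to a $\Lambda$-Lipschitz extension of $\gamma$ which is $X$-valued almost everywhere. Since $X$ is closed in $Z$, it is $X$-valued everywhere.
\end{proof}

\section{Factorization of Sobolev maps}\label{sec:fact}

\subsection{The metric defined by a maximal function}
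Let $s>1$ and let $g\in L^s_{loc}(\R^\ell)$ satisfy $\inf g>0$. For $r\ge0$ put
\[
w_r(x)=\sup_{t>r}\Big(\fint_{B_t(x)}g^s\Big)^{1/s},\qquad Y=\Big\{x\in\R^\ell:\int_0^1w_r(x)\,dr<\infty\Big\}.
\]
We assume that $w_1$ is finite at some point. Note that $w_r$ is nonincreasing in $r$, so $Y\supset\{w_0<\infty\}$.

\begin{proposition}[factorization]\label{prop:fact}
There is a metric $d$ on $Y$ with the following properties, where all constants depend only on $\ell$ and $s$.
\begin{enumerate}
\item[(a)] For $x,y\in Y$,
\[
C^{-1}d(x,y)\le\int_0^{|x-y|}\big(w_r(x)+w_r(y)\big)\,dr\le C\,d(x,y).
\]
\item[(b)] If $f\in W^{1,1}_{loc}(\R^\ell,\R^\nu)$ and $|\nabla f|\le g$, then every point of $Y$ is a Lebesgue point of $f$, and the precise representative of $f$ is $C$-Lipschitz on $(Y,d)$.
\item[(c)] $(Y,d)$ has Lipschitz $j$-fillings with constant $C$ for all integers $1\le j<s$.
\end{enumerate}
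\end{proposition}

\begin{proof}
Fix $s'<s$ larger than every integer below $s$.

\textbf{Step 1.} \emph{Properties of the weights.} Comparing concentric and shifted balls gives, for $r,r'>0$,
\begin{equation}\label{eq:doubling}
w_r(x)\le\Big(1+\frac{|r-r'|+|x-x'|}{r}\Big)^{\ell/s}w_{r'}(x').
\end{equation}
So $w_r$ is finite and continuous for $r>0$. On $B_r(x)$ we have $w_0\le w_r+(M(g^s1_{B_{2r}(x)}))^{1/s}$, where $M$ is the maximal operator. Since $s'<s$, the weak type inequality for $M$ yields, as in \cite{CR},
\begin{equation}\label{eq:CR}
\Big(\fint_{B_r(x)}w_0^{s'}\Big)^{1/s'}\le Cw_r(x).
\end{equation}
It follows that for every $\epsilon>0$ and every ball $B$
\begin{equation}\label{eq:A1}
\fint_Bw_\epsilon^{s'}\le C\min_{\bar B}w_\epsilon^{s'}.
\end{equation}
Indeed, if the radius $r$ of $B$ is at most $\epsilon$, this follows from \eqref{eq:doubling}. Otherwise we use $w_r\le w_\epsilon\le w_0$ together with \eqref{eq:CR} and \eqref{eq:doubling}.

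\textbf{Step 2.} \emph{The metric.} Let $d_\epsilon$ be the length metric on $\R^\ell$ with length element $w_\epsilon|dx|$. It is complete and geodesic, because $w_\epsilon$ is continuous and bounded below. It increases as $\epsilon\downarrow0$, and we put $d=\sup_\epsilon d_\epsilon\in[0,\infty]$.

Let $R=|x-y|>0$. A curve from $x$ to $y$ crosses each sphere $\partial B_r(x)$ with $\epsilon<r<R$, and on this sphere $w_\epsilon\ge w_r\ge w_r(x)/C$. Hence $\int_0^Rw_r(x)\,dr\le Cd(x,y)$, and similarly for $y$.

Conversely, average the lengths of the broken lines $[x,z]\cup[z,y]$ over $z\in B_{R/2}(\frac{x+y}2)$. This gives
\[
d_\epsilon(x,y)\le C\int_0^R\Big(\fint_{B_r(x)}w_0+\fint_{B_r(y)}w_0\Big)dr.
\]
By \eqref{eq:CR} we obtain the inequalities in (a), for all $x,y\in\R^\ell$. In particular, two distinct points are at finite distance if and only if both lie in $Y$.

For $f$ as in (b), Poincar\'e's inequality bounds the mean oscillation of $f$ on $B_r(x)$ by $Crw_r(x)\le C\int_{r/2}^rw_t(x)\,dt$. Summing over the radii $r=2^{1-i}R$, $i\ge0$, at $x$ and at $y$, we get (b) from (a).

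\textbf{Step 3.} \emph{Sobolev fillings for $d_\epsilon$.} Let $j\ge2$ and let $\gamma:\Sp^{j-1}\to(\R^\ell,d_\epsilon)$ be $L$-Lipschitz. The local Euclidean Lipschitz constant of $\gamma$ at $\xi$ is then at most $L/w_\epsilon(\gamma(\xi))$. We choose the origin of $\R^\ell$ on the image of $\gamma$.

For $z\in\bar B^j$ let $\Sigma_z\subset\Sp^{j-1}$ be the closed geodesic ball of center $z/|z|$ and radius $2\pi(1-|z|)$. It is the whole sphere when $|z|\le\frac12$. Using the Euclidean diameter, define
\[
\bar\gamma(z)=\min\{1,2|z|\}\,\gamma(z/|z|),\qquad\beta(z)=\diam\gamma(\Sigma_z),\qquad\mu(z)=\min_{\gamma(\Sigma_z)}w_\epsilon .
\]
The maps $\bar\gamma$ and $\beta$ are Lipschitz, and
\begin{equation}\label{eq:mu}
|\nabla\bar\gamma|+|\nabla\beta|\le CL/\mu\quad\text{a.e.}
\end{equation}
For $\beta$ this holds because the Hausdorff distance between $\Sigma_z$ and $\Sigma_{z'}$ is at most $C|z-z'|$. For $\bar\gamma$ we also use that $|\gamma|\le\pi L/\mu(z)$ when $|z|\le\frac12$.

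For $h\in B_1^\ell$ let $v_h=\bar\gamma+\beta h$. This map extends $\gamma$, and $w_\epsilon(v_h)|\nabla v_h|$ is a gradient bound for it with respect to $d_\epsilon$. The point $\bar\gamma(z)$ lies in the convex hull of $\gamma(\Sigma_z)$. So the closed ball of center $\bar\gamma(z)$ and radius $\beta(z)$ contains $\gamma(\Sigma_z)$, and \eqref{eq:A1} gives
\[
\fint_{B_1^\ell}w_\epsilon(v_h(z))^{s'}dh\le C\mu(z)^{s'}.
\]
(When $\beta(z)=0$ this is trivial.) By \eqref{eq:mu} and Fubini's theorem there is $h$ with $\|w_\epsilon(v_h)|\nabla v_h|\|_{L^{s'}(B^j)}\le CL$.

\textbf{Step 4.} \emph{Proof of (c).} The geodesic space $(\R^\ell,d_\epsilon)$ has Lipschitz $1$-fillings. By Step 3, Proposition \ref{prop:improve} and induction, it has Lipschitz $j$-fillings for all $j<s'$, with constants independent of $\epsilon$.

Let $\gamma:\Sp^{j-1}\to(Y,d)$ be $L$-Lipschitz. For each $\epsilon$ it has an extension $F_\epsilon$ which is $CL$-Lipschitz for $d_\epsilon$, and hence for $d_{\epsilon'}$ whenever $\epsilon'\ge\epsilon$. By the Arzel\`a--Ascoli theorem a subsequence converges uniformly as $\epsilon\to0$. The limit is $CL$-Lipschitz for every $d_{\epsilon'}$, hence for $d$. Its values are at finite distance from a point of $Y$, so they lie in $Y$.
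\end{proof}

\subsection{Proofs of Theorems C and D}

\begin{proof}[Proof of Theorem C]
We start with (2). Rescaling the metric of $X$, we may assume $\lambda=1$. Apply Proposition \ref{prop:fact} to $g+1$, with $s=p$. By (b), applied to the functions $\varphi\circ v$, the map $v:(Y,d)\to X$ is $C$-Lipschitz. By (a) we have $|x-y|\le Cd(x,y)$. On the closed set $G$ we have $w_0\le2$, so the inclusion $G\to(Y,d)$ is $C$-Lipschitz. It therefore suffices to extend this inclusion to a $C$-Lipschitz map $\Phi:\R^\ell\to(Y,d)$.

Triangulate $\R^\ell\setminus G$ at scale $\dist(\cdot,G)$ and send each vertex to a nearest point of $G$. Since $\ell<p$, property (c) and Lemma \ref{lem:skel} give an extension $\Phi$ which is $C$-Lipschitz on every simplex. It satisfies $d(\Phi(x),\bar x)\le C\dist(x,G)$ when $\bar x\in G$ is nearest to $x$. So $\Phi$ is continuous, and Lemma \ref{lem:glue} concludes the proof of (2).

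For (1), let $L=\Lip(v|_{\partial B^\ell})$ and $P(x)=2x/\max\{1,2|x|\}$. The map $v\circ P:\R^\ell\to X$ has the gradient bound $2g(2x)$ on $B_{1/2}$ and $2L$ outside. For $\lambda=C(\|g\|_{L^p}+L)$ the corresponding set $G$ contains the unit sphere. If $\Phi$ is given by (2), then $P\circ\Phi|_{\bar B^\ell}$ is the required map.
\end{proof}

\begin{proof}[Proof of Theorem D]
We use the following result of \cite{LWY}, from which the H\"older extension theorem of that paper is derived. If $X$ is as in the statement, there are $s>2$ and $A$ such that every $L$-Lipschitz curve $\Sp^1\to X$ is the trace of a map in $W^{1,s}(B^2,X)$ with a gradient bound of $L^s$-norm at most $AL$. Such a map is continuous on $\bar B^2$, and Theorem C(1) turns it into a $CL$-Lipschitz filling.

A closed manifold $N$ satisfies $(L_2)$ exactly when its universal cover has Lipschitz $2$-fillings. By the first part, this is equivalent to a quadratic isoperimetric inequality in the cover. By the filling theorem \cite{Bri}, that inequality holds if and only if the Dehn function of $\pi_1(N)$ is at most quadratic.
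\end{proof}

\section{Construction of the extensions}\label{sec:ext}
\noindent
In this section $m\ge1$ and $1<p<m+1$. We write $\delta(z)=1-|z|$ and fix a triangulation of the open ball $B^{m+1}$ at scale $\delta$. Given a closed set $N\subset\R^\nu$ and a nonconstant $\phi\in W^{1,p}(\Sp^m,N)$, we put
\[
E=\|\nabla\phi\|_{L^p(\Sp^m)},\qquad\tilde\phi(x)=\phi(x/|x|).
\]
Since $p<m+1$, we have $\tilde\phi\in W^{1,p}_{loc}(\R^{m+1},N)$.

\subsection{Extension to a skeleton}

\begin{lemma}[skeleton map]\label{lem:skelmap}
Let $j$ be an integer with $1\le j<p$. There are a map $u$ from the $j$-skeleton to $N$ and a function $W:B^{m+1}\to(0,\infty)$, comparable to a constant $W_\sigma$ on each simplex $\sigma$, with the following properties. The constants depend only on $m$ and $p$.
\begin{enumerate}
\item[(a)] $\|W\|_{L^{(m+1)p/m}}\le CE$.
\item[(b)] $u$ is $CW_\tau$-Lipschitz on each $j$-simplex $\tau$.
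\item[(c)] $\fint_\sigma|\tilde\phi-u(a)|\le CW_\sigma\diam\sigma$ for each $(m+1)$-simplex $\sigma$ and each vertex $a$ of $\sigma$.
\item[(d)] If $N$ is a closed manifold, $j<m$ and $\phi\in W^{1,j+1}$, then $u|_{\partial\tau}$ is null-homotopic for each $(j+1)$-simplex $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:fact} in $\R^{m+1}$ with $s=(j+p)/2$ and $g=|\nabla\tilde\phi|+E$. Since $N$ is closed, $\tilde\phi$ is a $C$-Lipschitz map from $(Y,d)$ to $N$. Let $W(z)=w_{\delta(z)}(z)$. By \eqref{eq:doubling} it is comparable to a constant on each simplex.

\textbf{Step 1.} \emph{Proof of (a).} Let $\xi\in\Sp^m$. For $t\le\frac12$, the mean of $|\nabla\tilde\phi|^s$ on $B_t(\xi)$ is at most $C$ times the mean of $|\nabla\phi|^s$ on $\Sp^m\cap B_{2t}(\xi)$. For $t\ge\frac12$ it is at most $CE^s$. Let $b=E+(M|\nabla\phi|^s)^{1/s}$, with the maximal operator of $\Sp^m$. Then $\|b\|_{L^p}\le CE$, because $s<p$. By \eqref{eq:doubling} and H\"older's inequality, for $0<r\le1$,
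\[
W((1-r)\xi)\le Cw_r(\xi)\le C\min\{b(\xi),Er^{-m/p}\}.
\]
Splitting the radial integral at $r=(E/b(\xi))^{p/m}$, we obtain
\[
\int_{B^{m+1}}W^{p+p/m}\le CE^{p/m}\int_{\Sp^m}b^p\le CE^{p+p/m}.
\]

\textbf{Step 2.} \emph{Proof of (b) and (c).} For each vertex $a$, \eqref{eq:CR} provides a point $\Gamma(a)\in B_{\delta(a)}(a)$ with $w_0(\Gamma(a))\le CW(a)$. Proposition \ref{prop:fact}(a) implies
\begin{equation}\label{eq:pointwise}
d(x,y)\le C|x-y|\,(w_0(x)+w_0(y)).
\end{equation}
Thus $d(\Gamma(a),\Gamma(a'))\le CW(a)|a-a'|$ for each edge $[a,a']$. By Proposition \ref{prop:fact}(c) and Lemma \ref{lem:skel}, $\Gamma$ extends to a map from the $j$-skeleton to $(Y,d)$ which is $CW_\tau$-Lipschitz on each simplex $\tau$. Then $u=\tilde\phi\circ\Gamma$ satisfies (b). To get (c), take $y=\Gamma(a)$ in \eqref{eq:pointwise}, average over $x\in\sigma$ and use \eqref{eq:CR}.

\textbf{Step 3.} \emph{Proof of (d).} We show that $\tilde\phi\circ\gamma$ is null-homotopic for every Lipschitz map $\gamma:\Sp^j\to(Y,d)$. Let $L=\Lip\gamma$. By Proposition \ref{prop:fact}(a), $\gamma$ is Lipschitz for the Euclidean metric, and $w_r(\gamma)|\nabla\gamma|\le CL$ a.e. for every $r>0$. Let $\bar\gamma:\bar B^{j+1}\to\R^{m+1}$ be a Euclidean Lipschitz extension.

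We have $\tilde\phi\in W^{1,j+1}_{loc}$, because $j+1\le m$. By smooth approximation and Fubini's theorem, for almost every $h\in\R^{m+1}$ the map $\tilde\phi(\bar\gamma+h)$ belongs to $W^{1,j+1}(B^{j+1},N)$. Its trace is $f_h=\tilde\phi(\gamma+h)\in W^{1,j+1}(\Sp^j,N)$, and $|\nabla f_h|\le g(\gamma+h)|\nabla\gamma|$. Such an $f_h$ is continuous and null-homotopic. Indeed, following \cite{SU}, one extends the filling radially outside the ball, mollifies, and projects onto $N$.

Now
\[
\fint_{B_r}\|\nabla f_h\|_{L^s}^s\,dh\le\int_{\Sp^j}w_r(\gamma)^s|\nabla\gamma|^s\le CL^s.
\]
Moreover $\fint_{B_r}\|f_h-\tilde\phi\circ\gamma\|_{L^1}dh\to0$ as $r\to0$, since all values of $\gamma$ are Lebesgue points of $\tilde\phi$. So a sequence of null-homotopic maps $f_h$ is bounded in $W^{1,s}(\Sp^j)$ and converges to $\tilde\phi\circ\gamma$ in $L^1$. As $s>j$, the convergence is uniform, and (d) follows.
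\end{proof}

\subsection{Extension to the ball}

\begin{proposition}[linear control]\label{prop:ext}
Let $1\le k\le m$ be an integer. Assume one of the following:
\begin{enumerate}
\item[(i)] $k<p$;
\item[(ii)] $1\le k-1<p$, $N$ is a closed manifold satisfying $(L_k)$, and either $\pi_{k-1}(N)=0$ or $\phi\in W^{1,k}$.
\end{enumerate}
Then $\phi$ is the trace of an $N$-valued map $u$ such that $\|\nabla u\|_{L^q}\le CE$ whenever $1\le q\le\frac{m+1}mp$ and $q<k+1$. If $k=p=m$, then also $\|\nabla u\|_{L^{m+1,\infty}}\le CE$. The constant depends only on $m,p,q$ in case (i), and also on $N$ in case (ii).
\end{proposition}

\begin{proof}
In case (i) apply Lemma \ref{lem:skelmap} with $j=k$. In case (ii) apply it with $j=k-1$. Then $u$ is null-homotopic on the boundary of each $k$-simplex, and we fill that simplex using $(L_k)$. In both cases we obtain a map from the $k$-skeleton to $N$ which is $CW_\tau$-Lipschitz on each simplex $\tau$.

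We extend $u$ to the simplices of dimensions $k+1,\dots,m+1$ in turn, making it constant along the rays from the barycenter. If $q<\dim\tau$, polar coordinates give $\fint_\tau|\nabla u|^q\le C\fint_{\partial\tau}|\nabla u|^q$. Hence $\int_\sigma|\nabla u|^q\le C\int_\sigma W^q$ on each $(m+1)$-simplex $\sigma$, and the traces on common faces agree. Summing over $\sigma$ and using Lemma \ref{lem:skelmap}(a), we get the $L^q$ estimate.

If $k=p=m$ there is only one radial step, and $|\nabla u(z)|\le CW_\sigma\diam\sigma/|z-x_\sigma|$ on $\sigma$, where $x_\sigma$ is the barycenter. So for all $t>0$
\[
t^{m+1}|\{|\nabla u|>t\}|\le C\sum_\sigma W_\sigma^{m+1}|\sigma|\le CE^{m+1}.
\]

It remains to identify the trace. By construction, for each vertex $a$ of an $(m+1)$-simplex $\sigma$,
\begin{equation}\label{eq:osc}
\fint_\sigma|u-u(a)|\le CW_\sigma\diam\sigma .
\end{equation}
With Lemma \ref{lem:skelmap}(c) this gives $\int|u-\tilde\phi|/\delta\le C\int W<\infty$. Since $u-\tilde\phi\in W^{1,1}(B^{m+1})$, its trace vanishes. Thus $u$ has trace $\phi$.
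\end{proof}

\subsection{Higher integrability}
We use Gehring's lemma in the following form \cite[Ch. V]{Gi}. Suppose that $p<q$ and that $0\le f\in L^q_{loc}$ satisfies
\[
\Big(\fint_{B_r}f^q\Big)^{1/q}\le C\Big(\fint_{B_{2r}}f^p\Big)^{1/p}
\]
for all concentric balls, or cubes, compactly contained in a domain. Then such an inequality holds with the exponents $(q+\epsilon,q)$ in place of $(q,p)$. Here $\epsilon>0$ and the new constant depend only on $C,p,q$ and the dimension.

\begin{proof}[Proof of Corollary \ref{cor:gehring}]
Let $k=\lfloor q\rfloor$. Choose $p<q$ so close to $q$ that $q\le\frac{m+1}mp$ and that $p$ exceeds every integer smaller than $q$. Given $B_{2r}\Subset\Omega$, choose $t\in(r,2r)$ such that the trace of $u$ on $\partial B_t$ is in $W^{1,q}$ and $\fint_{\partial B_t}|\nabla u|^p\le C\fint_{B_{2r}}|\nabla u|^p$. Proposition \ref{prop:ext}, rescaled to $B_t$, provides a competitor. Comparing $u$ with it gives the hypothesis of Gehring's lemma for $f=|\nabla u|$.
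\end{proof}

\section{Obstructions and end of the proofs}\label{sec:nec}

\subsection{Fillings in the conformal exponent}
Theorem C does not apply to $W^{1,k}$ fillings of $(k-1)$-spheres. We treat them with the next lemma.

\begin{lemma}[gain of integrability]\label{lem:conf}
Let $N$ be a closed manifold and $k\ge2$. Suppose that every $L$-Lipschitz map $\Sp^{k-1}\to N$ is the trace of a map $v\in W^{1,k}(B^k,N)$ with $\|\nabla v\|_{L^k}\le AL$. Then the same holds in $W^{1,s}$ for some $s>k$, with another constant.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Fix $p\in(k-1,k)$. We claim that every $\phi\in W^{1,p}(\Sp^{k-1},N)$ has an $N$-valued extension $u$ with
\begin{equation}\label{eq:confext}
\|\nabla u\|_{L^k(B^k)}\le C\|\nabla\phi\|_{L^p(\Sp^{k-1})}.
\end{equation}
Apply Lemma \ref{lem:skelmap} with $m=j=k-1$, and fill each $k$-simplex $\sigma$ using the hypothesis. Then $\int_\sigma|\nabla u|^k\le C\int_\sigma W^k$, which gives \eqref{eq:confext} because $k\le\frac{m+1}mp$. Poincar\'e's inequality with boundary values gives \eqref{eq:osc}, so the trace is $\phi$ as before.

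\textbf{Step 2.} By a bi-Lipschitz change of variables we may replace $B^k$ with $Q=(-1,1)^k$. Let $\gamma:\partial Q\to N$ be $L$-Lipschitz, and let $v$ minimize $\int_Q|\nabla v|^k$ among its $N$-valued extensions. Put $f=|\nabla v|+L$, so that $\|f\|_{L^k(Q)}\le CL$.

Let $x\in\bar Q$ and $r\le\frac12$, and write $Q_t=Q\cap(x+(-t,t)^k)$. For $t\le1$ this is a box with sides between $t$ and $2t$. Choose $t\in(r,2r)$ such that the trace of $v$ on $\partial Q_t$ is in $W^{1,p}$, and the mean of the $p$-th power of its tangential gradient is at most $C\fint_{Q_{2r}}f^p$. Minimality and \eqref{eq:confext} give
\[
\Big(\fint_{Q_r}f^k\Big)^{1/k}\le C\Big(\fint_{Q_{2r}}f^p\Big)^{1/p}.
\]
Extend $f$ to $\R^k$ by repeated reflection. The same inequality then holds on all full cubes with $r\le\frac12$. Gehring's lemma yields $\|f\|_{L^s(Q)}\le C\|f\|_{L^k(Q)}\le CL$ for some $s>k$ independent of $\gamma$.
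\end{proof}

\subsection{Extensions produce fillings}
The first assertion below is the topological obstruction of \cite{HL,BD}. We obtain the second by concentrating the same example.

\begin{proposition}[necessity]\label{prop:nec}
Let $p,q,k$ be as in Theorem A, with $k>p$, and let $N$ be a closed manifold. If every $\phi\in W^{1,p}(\Sp^m,N)$ has an extension in $W^{1,q}(B^{m+1},N)$, then $\pi_{k-1}(N)=0$. If $N$ has controlled extensions, then it has Lipschitz $k$-fillings.
\end{proposition}

\begin{proof}
We have $2\le k\le m$. Write $x=(x',x'')\in\R^k\times\R^{m-k}$. By Sard's theorem there is a smooth $F:\R^m\to\R^k$ which has $0$ as a regular value, equals $x'$ near the origin, and equals a nonzero constant outside the unit ball. Since $p<k$, the map $\theta=F/|F|$ has gradient in $L^p$.

Fix a chart which identifies a neighborhood of a boundary point of $\bar B^{m+1}$ with a half-ball of radius $2$ in $\R^m\times[0,\infty)$. Let $\gamma:\Sp^{k-1}\to N$ be $L$-Lipschitz and put $t=\min\{1,L^{-p/(m-p)}\}$. Define $\phi(x)=\gamma(\theta(x/t))$ in the chart, and extend it by a constant to $\Sp^m$. Then
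\[
\|\nabla\phi\|_{L^p}\le CLt^{(m-p)/p}\le C.
\]
Let $u\in W^{1,q}$ be an $N$-valued extension of $\phi$ and put $U=u(t\,\cdot)$ in the chart. Near the origin the trace of $U$ is $\gamma(x'/|x'|)$. Since $(m+1)/q=m/p$,
\[
\|\nabla U\|_{L^q}\le Ct^{1-m/p}\|\nabla u\|_{L^q}=C\max\{1,L\}\|\nabla u\|_{L^q}.
\]
For a small fixed $c>0$, consider the $k$-dimensional hemispheres
\[
\{|x'|^2+x_{m+1}^2=r^2,\ x_{m+1}>0,\ x''=b\},\qquad c<r<2c,\quad|b|<c.
\]
By Fubini's theorem, the restriction of $U$ to one of them gives a map $v\in W^{1,q}(B^k,N)$ with trace $\gamma$ and $\|\nabla v\|_{L^q}\le C\|\nabla U\|_{L^q}$. As $q\ge k$, the map $\gamma$ is null-homotopic, by the argument of \cite{SU} recalled above. This proves the first assertion.

If extensions are controlled, we may take $\|\nabla u\|_{L^q}\le f(C)$, so that $\|\nabla v\|_{L^q}\le C\max\{1,L\}$. For small $L$ we project a cone instead. Thus every $\gamma$ has a filling with $\|\nabla v\|_{L^q}\le CL$. If $q>k$, Theorem C(1) gives a $CL$-Lipschitz filling. If $q=k$, we first apply Lemma \ref{lem:conf}.
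\end{proof}

\subsection{End of the proofs of Theorems A and B}
For $1<p<m$ we have $p<q<p+1$ and $q<m+1$. Hence $1\le k\le m$ and $k-1<p$.

Theorem A(1) is case (i) of Proposition \ref{prop:ext}. Theorem A(3) and the sufficiency in Theorem A(2) follow from case (ii). The necessity in Theorem A(2) is Proposition \ref{prop:nec}.

Spheres satisfy $(L_k)$ for all $k$. So Theorem B(1) follows from Theorem A and from the first assertion of Proposition \ref{prop:nec}. Theorem B(2) is case (ii) of Proposition \ref{prop:ext} with $k=p=m$. \qed

\appendix
\section{Whitney triangulations}\label{sec:whitney}
\noindent
The following facts are standard, see for instance \cite{LS} for more general extension results. We include the short proofs.

\begin{lemma}[triangulation at scale $\rho$]\label{lem:triang}
Let $\Omega\subsetneq\R^\ell$ be open, and let $\rho:\Omega\to(0,\infty)$ be $1$-Lipschitz with $\rho\le\dist(\cdot,\R^\ell\setminus\Omega)$. Then $\Omega$ has a locally finite triangulation whose simplices belong to a finite set of similarity classes depending only on $\ell$, and
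\[
\rho(x)/C(\ell)\le\diam\sigma\le\rho(x)/10\qquad\text{if }x\in\sigma,\ \dim\sigma\ge1.
\]
\end{lemma}

\begin{proof}
Take the maximal closed dyadic cubes $Q\subset\Omega$ with $10\diam Q\le\min_Q\rho$. They cover $\Omega$, and maximality gives $\rho\le22\diam Q$ on $Q$. So the sides of two touching cubes differ by a factor at most $2$. The relative interiors of the faces of these cubes are pairwise nested or disjoint, and the minimal ones partition $\Omega$. Triangulate the minimal faces in order of increasing dimension, coning each from its center over its boundary. In a cube of side $h$ all vertices lie in $\frac h4\mathbb Z^\ell$, which gives the claims.
\end{proof}

\begin{lemma}[extension over skeleta]\label{lem:skel}
Consider such a triangulation, and let $\lambda:\Omega\to(0,\infty)$ satisfy $\sup_\sigma\lambda\le A\inf_\sigma\lambda$ on each simplex. Let $(X,d)$ have Lipschitz $i$-fillings with constant $A$ for $1\le i\le j$. Let $V$ map the vertices to $X$, with $d(V(a),V(b))\le\lambda(a)|a-b|$ for each edge $[a,b]$. Then $V$ extends to the $j$-skeleton with $\Lip(V|_\sigma)\le C(\ell,A)\inf_\sigma\lambda$ on each of its simplices.
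\end{lemma}

\begin{proof}
We argue by induction on the dimension. Up to scaling, each simplex is uniformly bi-Lipschitz to a ball. If its dimension is at least $2$, its boundary is uniformly quasiconvex, so a Lipschitz bound on each face gives one on the whole boundary. We can therefore apply the filling hypothesis.
\end{proof}

\begin{lemma}[gluing]\label{lem:glue}
Let $V$ be a continuous map from $\R^\ell$ to a metric space. If $V$ is $\Lambda$-Lipschitz on $\R^\ell\setminus\Omega$ and on each simplex of such a triangulation of $\Omega$, then $V$ is $\Lambda$-Lipschitz.
\end{lemma}

\begin{proof}
By local finiteness and continuity, the bound holds for the endpoints of any segment whose interior lies in $\Omega$. Any other segment can be cut at its first and last points outside $\Omega$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} E. Acerbi, N. Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. 86 (1984).

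\bibitem{ACP} G. Alberti, M. Cs\"ornyei, D. Preiss, \emph{Structure of null sets in the plane and applications}, European Congress of Mathematics, Eur. Math. Soc., 2005.

\bibitem{AS} N. Alon, J. Spencer, \emph{The probabilistic method}, 3rd ed., Wiley, 2008.

\bibitem{BM} A. Berdnikov, F. Manin, \emph{Scalable spaces}, Invent. Math. 229 (2022).

\bibitem{Be} F. Bethuel, \emph{A new obstruction to the extension problem for Sobolev maps between manifolds}, J. Fixed Point Theory Appl. 15 (2014).

\bibitem{BD} F. Bethuel, F. Demengel, \emph{Extensions for Sobolev mappings between manifolds}, Calc. Var. Partial Differential Equations 3 (1995).

\bibitem{Br} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. 44 (1991).

\bibitem{Bri} M. Bridson, \emph{The geometry of the word problem}, in: Invitations to geometry and topology, Oxford Univ. Press, 2002.

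\bibitem{BVS} B. Bulanyi, J. Van Schaftingen, \emph{Singular extension of critical Sobolev mappings under an exponential weak-type estimate}, J. Funct. Anal. 288 (2025).

\bibitem{CR} R. Coifman, R. Rochberg, \emph{Another characterization of BMO}, Proc. Amer. Math. Soc. 79 (1980).

\bibitem{DS} G. David, S. Semmes, \emph{Strong $A_\infty$ weights, Sobolev inequalities and quasiconformal mappings}, in: Analysis and partial differential equations, Dekker, 1990.

\bibitem{FK} J. Fischer, O. Kneuss, \emph{Bi-Sobolev solutions to the prescribed Jacobian inequality in the plane with $L^p$ bounds and applications to nonlinear elasticity}, J. Differential Equations 266 (2019).

\bibitem{Gi} M. Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton Univ. Press, 1983.

\bibitem{HKL} R. Hardt, D. Kinderlehrer, F.-H. Lin, \emph{Stable defects of minimizers of constrained variational principles}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 5 (1988).

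\bibitem{HL} R. Hardt, F.-H. Lin, \emph{Mappings minimizing the $L^p$ norm of the gradient}, Comm. Pure Appl. Math. 40 (1987).

\bibitem{LS} U. Lang, T. Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. (2005).

\bibitem{LWY} A. Lytchak, S. Wenger, R. Young, \emph{Dehn functions and H\"older extensions in asymptotic cones}, J. Reine Angew. Math. 763 (2020).

\bibitem{Mi} G. Minty, \emph{Monotone (nonlinear) operators in Hilbert space}, Duke Math. J. 29 (1962).

\bibitem{MVS} P. Mironescu, J. Van Schaftingen, \emph{Trace theory for Sobolev mappings into a manifold}, Ann. Fac. Sci. Toulouse Math. 30 (2021).

\bibitem{PR} M. Petrache, T. Rivi\`ere, \emph{Global gauges and global extensions in optimal spaces}, Anal. PDE 7 (2014). Statements are numbered as in arXiv:1302.5659.

\bibitem{PVS} M. Petrache, J. Van Schaftingen, \emph{Controlled singular extension of critical trace Sobolev maps from spheres to compact manifolds}, Int. Math. Res. Not. (2017).

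\bibitem{Re} Yu. G. Reshetnyak, \emph{Sobolev-type classes of functions with values in a metric space}, Siberian Math. J. 38 (1997).

\bibitem{SU} R. Schoen, K. Uhlenbeck, \emph{Boundary regularity and the Dirichlet problem for harmonic maps}, J. Differential Geom. 18 (1983).

\bibitem{VS} J. Van Schaftingen, \emph{The extension of traces for Sobolev mappings between manifolds}, arXiv:2403.18738.

\end{thebibliography}

\end{document}
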